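\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[all]{xy}
\usepackage[hidelinks]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{introprop}[introtheorem]{Proposition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pit}{\pi_1^{\mathrm{t}}}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

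\begin{document}

\title{Twisted Frobenius operators, solitary pencils\\ and fundamental groups of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a smooth connected curve over an algebraic closure of a finite field, we show that it has a dense open subset that is determined, as a scheme, by the isomorphism type of its tame fundamental group. This proves a conjecture of Tamagawa for a cofinal family of open subsets of every curve, in every genus and every positive characteristic. We also show that a complete curve is determined by the tame fundamental group of \emph{any} sufficiently small open subset. The proofs use the multiplicity of zero for Frobenius operators twisted by characters, together with auxiliary cyclic covers that carry a unique pencil of low degree. They have a parallel in a spectral criterion of Cornelissen and Peyerimhoff for the equivalence of Riemannian covers.
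\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $U$ and $U'$ be smooth connected curves over an algebraic closure $k$ of $\F_p$, and suppose that their tame fundamental groups $\pit(U)$ and $\pit(U')$ are isomorphic as profinite groups. Over the complex numbers this would say little, since there the group depends only on the genus and the number of punctures. Harbater \cite{Harbater} asked whether over $k$ the fundamental group remembers the curve, and Tamagawa \cite{TSurvey} conjectured that, if $U$ is hyperbolic, then $U$ and $U'$ are isomorphic as schemes. (One cannot ask for a $k$-isomorphism, because conjugating a curve by an automorphism of $k$ does not change the group.) If this conclusion holds for all $U'$, we say that $U$ is \emph{determined} by $\pit(U)$. The difficulty is that the group is purely geometric: it does not come with the action of a Frobenius element.

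\medskip

Two kinds of results are known. The \textbf{first kind} proves the conjecture in low genus: Tamagawa settled genus zero \cite{T99,T03}, and Sarashina treated once-punctured elliptic curves \cite{Sarashina}. The \textbf{second kind} holds in every genus but leaves a finite ambiguity: extending work of Raynaud \cite{Raynaud02} and of Pop and Sa\"{\i}di \cite{PopSaidi}, Tamagawa showed that only finitely many curves share a given tame fundamental group \cite{T04}. We know of no earlier result that removes this ambiguity for open subsets of an arbitrary curve of genus at least two. Our main result does so.

\begin{introtheorem}\label{main}
Every smooth connected curve over $k$ has a dense open subset that is determined by its tame fundamental group. More precisely, let $X$ be a complete curve of genus $g\geq 1$ with Jacobian $J$, and let $P_0\in X(k)$.
\begin{enumerate}
\item Suppose $g\geq 2$. For a finite set $\cP$ of primes, let $S_\cP$ be the finite set of points $P$ such that all prime factors of the order of $[P-P_0]$ in $J(k)$ belong to $\cP$. Then $X-S_\cP$ is determined by $\pit(X-S_\cP)$ for all sufficiently large $\cP$.
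\item Suppose $g=1$, with origin $P_0$. Then $X-X[n]$ is determined by $\pit(X-X[n])$ for all sufficiently divisible $n$.
\end{enumerate}
\end{introtheorem}

Every point of $J(k)$ has finite order, so every finite subset of $X(k)$ lies in one of the sets that are removed. The first sentence of the theorem therefore follows from (1), (2) and Tamagawa's result in genus zero. If we only want to recover the complete curve, the punctures need not be in special position.

\begin{introtheorem}\label{main2}
Every complete curve $X$ over $k$ has a finite subset $S_0$ with the following property. If $S\supseteq S_0$ is finite and $U'$ is a smooth connected curve with $\pit(U')\cong\pit(X-S)$, then the completion of $U'$ is isomorphic to $X$ as a scheme.
\end{introtheorem}

The tame fundamental group of an affine curve can be recovered from its \'etale fundamental group \cite[\S 1]{T99}, so we also find the following.

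\begin{introcorollary}
Theorems \textup{\ref{main}} and \textup{\ref{main2}} remain true with the \'etale fundamental group in place of the tame one.
\end{introcorollary}

Our strategy resembles that of Cornelissen and Peyerimhoff \cite{CP}, who build on an idea of de Smit \cite{Lseries}. They show that, under a homological condition, a Riemannian cover is determined by the multiplicity of zero in the spectra of twisted Laplacians. Such multiplicities only detect a linear equivalence relation, namely isomorphism of induced representations. To reach a geometric conclusion, they pass to an auxiliary abelian cover on which a \emph{solitary} character makes the relevant structure unique.

Our proof has two analogous steps, with different objects. The Laplacian is replaced by Frobenius acting on coherent cohomology, twisted by a character. The multiplicity of zero is then a group-theoretic invariant, and it gives weak information about linear equivalence of divisors (Section \ref{detect}). The solitary character is replaced by a \emph{solitary pencil} on a cyclic cover of large prime degree, whose uniqueness turns this information into an exact statement about fibres of functions (Section \ref{unique}). The outcome is the following intermediate result, in which every point of $X$ is a puncture. The terminology is explained in Subsection \ref{setup}.

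\begin{introprop}\label{mainprop}
Let $X$ and $X'$ be complete curves and $S'\subseteq X'(k)$. If $\pi(X,X(k))\to\pi(X',S')$ is a cuspidal isomorphism, then the associated bijection $X(k)\to S'$ is induced by an isomorphism of schemes $X\to X'$.
\end{introprop}

Theorem \ref{main2} follows by compactness from this and Tamagawa's finiteness theorem, and a second use of twisted Frobenius operators gives Theorem \ref{main}.

Several tools come from elsewhere. The theta divisor that we use is Raynaud's \cite{Raynaud82}. Studying ramified characters through the $p$-adic digits of their exponents is a method of Tamagawa \cite{T03}. Reconstruction from linear equivalence goes back to Bogomolov, Korotiaev and Tschinkel \cite{BKT} and Zilber \cite{Zilber}, and the final appeal to projective geometry is as in \cite{BT,KLOS}.

We do not prove the full conjecture. It remains open for complete curves and for arbitrary sets of punctures, and our proof gives no bound for the size of $S_0$, $\cP$ or $n$.

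\section*{``Leitfaden''}

The sections depend on each other as shown below. Proposition \ref{mainprop} is Proposition \ref{birational}, Theorem \ref{main2} is contained in Theorem \ref{approx}, and Theorem \ref{main} is proven in Subsection \ref{final}.
$$\xymatrix{\ref{curves}\ar[r]&\ref{twisted}\ar[r]\ar@/_1.3pc/[rrrr]&\ref{detect}\ar[r]&\ref{unique}\ar[r]&\ref{complete}\ar[r]&\ref{punctures}}$$

\section{Curves, covers and cuspidal isomorphisms}\label{curves}

In this section, we fix notation and state the results of Tamagawa that we use.

\subsection{Setup}\label{setup}
A \emph{complete curve} is a smooth connected projective curve over $k$. A \emph{marked curve} $(X,S)$ is a complete curve with a subset $S\subseteq X(k)$, finite or infinite, of at least three points. Let $\pi(X,S)$ be the Galois group of the maximal extension of $k(X)$ that is tamely ramified above $S$ and unramified elsewhere. For finite $S$, this is the topologically finitely generated group $\pit(X-S)$. In general, it is the inverse limit of these groups over the finite subsets of $S$. An open subgroup is of the form $\pi(Y,\Sigma)$, where $Y\to X$ is finite and $\Sigma$ is the preimage of $S$. We call $(Y,\Sigma)$ a \emph{cover} of $(X,S)$.

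Each point above $S$ of the maximal extension has an inertia group, canonically isomorphic to $\widehat{\Z}'(1)=\varprojlim_{p\nmid N}\mu_N(k)$. Distinct points have distinct inertia groups \cite[\S 5]{T03}.

\begin{definition}
An isomorphism $\alpha\colon\pi(X,S)\to\pi(X',S')$ is \emph{cuspidal} if it induces a bijection between the inertia groups, and acts on all of them, identified with $\widehat{\Z}'(1)$, as multiplication by one and the same element $u$ of the closure of $p^{\Z}$ in $(\widehat{\Z}')^*$.
\end{definition}

Such an $\alpha$ sends each cover $(Y,\Sigma)$ to a cover $(Y',\Sigma')$ and restricts to a cuspidal isomorphism between their groups. It gives a bijection $\Sigma\to\Sigma'$, written $P\mapsto P'$, which we extend linearly to divisors. These bijections commute with the maps between covers. Dividing by inertia groups, we obtain cuspidal isomorphisms for all subsets of $\Sigma$ with at least three points, and also an isomorphism $\pi_1(Y)\cong\pi_1(Y')$. In particular, $Y$ and $Y'$ have the same genus.

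\subsection{Results of Tamagawa}

\begin{theorem}[{\cite{T03,T04}}]\label{tamagawa}
Let $(X,S)$ be a marked curve with $S$ finite.
\begin{enumerate}
\item If $U'$ is a smooth connected curve and $\alpha\colon\pi(X,S)\to\pit(U')$ is an isomorphism, then $U'=X'-S'$ for a marked curve $(X',S')$ with $|S'|=|S|$, and $\alpha$ is cuspidal.
\item Up to $k$-isomorphism, there are only finitely many such $U'$.
\end{enumerate}
\end{theorem}

Part (2) is the main theorem of \cite{T04}. For (1), the genus, the number of punctures and the inertia groups are recovered in \cite[Thms.\ 4.1 \& 5.2]{T03}. The scalar $u$ is the same at all points, because the kernel of the map from $\widehat{\Z}'(1)^S$ to the abelianisation is the diagonal. By \cite[Prop.\ 5.3]{T03}, raising to the power $u$ on $k^*$ respects the addition of $k$, which means that $u$ lies in the closure of $p^{\Z}$.

\section{Characters, twisted Frobenius operators and chains}\label{twisted}

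In this section, $(Y,\Sigma)$ is a marked curve of genus $g\geq 1$, and $\alpha\colon\pi(Y,\Sigma)\to\pi(Y',\Sigma')$ is a cuspidal isomorphism. We write $J=\Pic^0(Y)$ for the group of $k$-points of the Jacobian, and use additive notation in Picard groups. Objects attached to $Y'$ carry a prime.

\subsection{Twisted Frobenius operators}
A \emph{character} is a continuous homomorphism $\chi\colon\pi(Y,\Sigma)\to k^*$. Let $N$ be prime to $p$. By Kummer theory, the characters with $\chi^N=1$ form the group of pairs $(L,D)$, where $L\in\Pic(Y)$, the divisor $D=\sum n_PP$ is supported in $\Sigma$, and $NL+[D]=0$, modulo the pairs $(-[A],NA)$ with $A$ supported in $\Sigma$. The \emph{exponent} $n_P/N\in\Q/\Z$ describes the restriction of $\chi$ to the inertia groups above $P$. If $\dv f$ is supported in $\Sigma$, we write $\chi_{f,N}$ for the character given by $(0,\dv f)$. Its kernel corresponds to $k(Y)(f^{1/N})$. This description of characters also holds in genus zero.

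Let $Y_\chi\to Y$ be the cover that belongs to $\ker\chi$. If $(L,D)$ is the representative with $0\leq n_P<N$, then $L$ is an eigensheaf of the direct image of $\cO_{Y_\chi}$, and we fix signs so that it is the one for $\chi$. For $N=p^t-1$, the \emph{twisted Frobenius operator} is the semilinear map
$$\Phi_\chi\colon\Ho^1(Y,L)\to\Ho^1(Y,L^{\otimes p^t})\cong\Ho^1(Y,L(-D))\to\Ho^1(Y,L).$$
The space $\Ho^1(Y,L)$ is the direct sum of a part on which $\Phi_\chi$ is nilpotent and a part on which it is bijective. The dimension of the former is the \emph{multiplicity of zero}. The dimension $h(\chi)$ of the latter is the generalised Hasse--Witt invariant. By Artin--Schreier theory, $h(\chi)$ is the dimension of the $\chi$-eigenspace of $\mathrm{Hom}(\pi_1(Y_\chi),\F_p)\otimes k$. This module is defined over $\F_p$, so $h(\chi^p)=h(\chi)$. The following is now immediate.

\begin{lemma}\label{char}
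The map $\chi\mapsto\chi':=(\chi\circ\alpha^{-1})^u$ is an isomorphism of character groups. We have $\ker\chi'=\alpha(\ker\chi)$ and $h(\chi')=h(\chi)$, and the exponent of $\chi'$ at $P'$ equals that of $\chi$ at $P$. \qed
\end{lemma}

\subsection{Raynaud's theta divisor}
Let $\mathrm{Fr}$ be the absolute Frobenius of $Y$, and set
$$\mathcal B:=\mathrm{Fr}_*\cO_Y/\cO_Y,\qquad \Theta:=\{M\in J\colon\Ho^0(Y,\mathcal B\otimes M)\neq 0\}.$$
By \cite[Th\'eor\`eme 4.1.1]{Raynaud82}, $\Theta$ is the support of an effective divisor algebraically equivalent to $p-1$ times the principal polarisation. This divisor is ample, so the group
$$T:=\{\delta\in J\colon\Theta+\delta=\Theta\}$$
is finite. Since all points of $J$ have finite order, $\Theta+\delta\subseteq\Theta$ already implies $\delta\in T$.

\begin{lemma}\label{step}
Let $M\in J$ and let $E$ be a reduced effective divisor of degree $s\geq 1$. The $p$-th power map
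$$\Ho^1(Y,M(-E))\to\Ho^1(Y,M^{\otimes p}(-E))$$
is a map between spaces of dimension $g-1+s$, and it is bijective if and only if $M\notin\Theta$.
\end{lemma}

\begin{proof}
The injection $M\to\mathrm{Fr}_*M^{\otimes p}$ has cokernel $\mathcal B\otimes M$. It induces a bijection $M|_E\to M^{\otimes p}|_E$, because $E$ is reduced and $k$ is perfect. By the snake lemma, $M(-E)\to\mathrm{Fr}_*(M^{\otimes p}(-E))$ also has cokernel $\mathcal B\otimes M$. Both line bundles have degree $-s$. Hence they have no sections, their $\Ho^1$ has dimension $g-1+s$, and the kernel of our map is $\Ho^0(Y,\mathcal B\otimes M)$.
\end{proof}

\subsection{Chains}
We now single out characters for which $\Phi_\chi$ is a composition of maps of this kind. Fix $t\geq 3$ and set $N=p^t-1$.

\begin{definition}
A \emph{chain} of period $t$ is a family $c=(E_i,M_i)_{i\in\Z/t\Z}$, where the $E_i$ are divisors of one common degree supported in $\Sigma$, and the \emph{states} $M_i\in J$ satisfy
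\begin{equation}\label{rec}
M_{i+1}=pM_i+[E_{i+1}-E_i].
\end{equation}
The chain is \emph{reduced} if the $E_i$ are reduced, effective and not all equal. It is \emph{singular} if $M_i\in\Theta$ for some $i$. Its \emph{support} is the union of the supports of the $E_i$.
\end{definition}

Chains of period $t$ form a group under addition. With $L_i:=M_i-[E_i]$, relation \eqref{rec} reads $L_{i+1}=pL_i+(p-1)[E_i]$. Thus
\begin{equation}\label{digits}
NL_0+[D]=0\quad\text{for}\quad D:=(p-1)\sum_{i=0}^{t-1}p^{t-1-i}E_i,
\end{equation}
and $(L_0,D)$ defines a character $\chi_c$. The map $c\mapsto\chi_c$ is a homomorphism, and the shift $i\mapsto i+1$ corresponds to $\chi\mapsto\chi^p$. For fixed divisors $E_i$, it is a bijection from the chains with these divisors to the characters killed by $N$ whose exponents are given by $D/N$.

By Lemma \ref{char}, there is therefore a unique chain $c'$ on $Y'$ with divisors $E_i'$ and character $(\chi_c)'$. The map $c\mapsto c'$ is an isomorphism of groups that commutes with the shift. The next proposition is the only place where the invariants $h(\chi)$ are used.

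\begin{proposition}\label{singular}
A reduced chain $c$ is singular if and only if $c'$ is singular.
\end{proposition}

\begin{proof}
A chain with constant divisor $E$ and zero states has trivial character, so its image also has zero states. Subtracting such a chain, we may assume that no point lies in all the $E_i$. Their degree $s$ is still positive, and the coefficients of $D$ in \eqref{digits} lie in $[0,N)$. Now $\Phi_{\chi_c}$ is the composition of the $t$ maps
$$\Ho^1(Y,M_i(-E_i))\to\Ho^1(Y,M_i^{\otimes p}(-E_i))\cong\Ho^1(Y,M_{i+1}(-E_{i+1})).$$
By Lemma \ref{step}, $c$ is singular if and only if $h(\chi_c)<g-1+s$. The same holds for $c'$, and $h(\chi_{c'})=h(\chi_c)$.
\end{proof}

\begin{example}\label{elementary}
We use two special kinds of chains.
\begin{enumerate}
\item An \emph{unramified chain} has $E_i=0$ and $M_i=p^i\eta$ for some $\eta\in J[N]$. On these chains, $c\mapsto c'$ gives an isomorphism $J[N]\to J'[N]$.
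\item Let $F$ and $\tilde F$ be disjoint, reduced, linearly equivalent effective divisors supported in $\Sigma$. The \emph{elementary chain} $z(F,\tilde F;j)$ has $E_j=F$, $E_i=\tilde F$ for $i\neq j$, and all states zero. By \eqref{rec}, the states $\delta_i$ of its image satisfy
\begin{equation}\label{jump}
\delta_j-p\delta_{j-1}=[F'-\tilde F'].
\end{equation}
If $F-\tilde F=\dv f$, the character of $z(F,\tilde F;t-1)$ is $\chi_{f,N}^{p-1}$.
\end{enumerate}
\end{example}

Adding an elementary chain does not change the states on $Y$, but it might change them on $Y'$. We exploit this asymmetry in what follows.

\section{Detecting linear equivalence through twisted operators}\label{detect}

In this section, all points of $Y$ are marked. We do not assume this for $Y'$.

\subsection{Pencils on $Y$ give pencils on $Y'$}

\begin{proposition}\label{cube}
Let $\alpha\colon\pi(Y,Y(k))\to\pi(Y',\Sigma')$ be cuspidal. Let $F_1,F_2,\dots$ be an infinite sequence of pairwise disjoint, reduced, linearly equivalent effective divisors on $Y$. Then $F_a'$ and $F_b'$ are linearly equivalent for some $a\neq b$.
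\end{proposition}

\begin{proof}
This is clear in genus zero, so let $g\geq 1$. Suppose that the classes $[F_a']$ are all distinct. Passing to a subsequence, we may assume that the classes $[F'_{2m}-F'_{2m+1}]$ for $m\geq1$ are all distinct. Choose $t\geq 3$ such that $N=p^t-1$ satisfies $N^2>|T|$. Let $\Xi\subset (J')^t$ be the closed set of tuples with at least one coordinate in $\Theta'$.

\emph{Step 1: an invariant closed subset of $\Xi$.} Let $\Delta_m\subset(J')^t$ consist of $0$ and the $t$ state vectors of the chains $z(F_{2m},F_{2m+1};j)'$. For a finite set $I$ of indices, put
$$Z_I:=\Big\{y\in(J')^t\colon y+\sum_{m\in I}\Delta_m\subseteq\Xi\Big\}.$$
These sets are closed and invariant under the shift, and they decrease as $I$ grows. By noetherianity, we can fix $I$ such that $Z:=Z_I$ is minimal. For $m\notin I$, the equality $Z_{I\cup\{m\}}=Z$ says that $Z+\Delta_m\subseteq Z$. All points have finite order, so $\Delta_m$ lies in the stabiliser of $Z$ for translation.

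This stabiliser is a closed subgroup, and it is infinite by \eqref{jump}. Its identity component $A$ is therefore a non-zero abelian subvariety of $(J')^t$. As $A$ is invariant under the shift, $A_0:=\pr_i(A)$ is a non-zero abelian subvariety of $J'$ that does not depend on $i$. Let $B\subseteq J[N]$ correspond to $A_0[N]$ under the isomorphism of Example \ref{elementary}(1). Then $|B|\geq N^2$.

\emph{Step 2: twisting singular chains by $B$.} Let $R$ be the union of the supports of $F_{2m}$ and $F_{2m+1}$ for $m\in I$. Let $b$ be a singular reduced chain whose support avoids $R$. Add to $b$, for each $m\in I$, at most one of the chains $z(F_{2m},F_{2m+1};j)$. The result is reduced and has the same states as $b$, so its image is singular by Proposition \ref{singular}. This means that the state vector $(M_i')$ of $b'$ lies in $Z$. Hence $(M_i')+A\subseteq\Xi$. As $A$ is irreducible, there is an $i$ with $M_i'+A_0\subseteq\Theta'$.

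It follows that $b'$ remains singular when we add an unramified chain with states in $A_0[N]$. By Proposition \ref{singular} again, $b$ remains singular when we add an unramified chain with states in $B$.

\emph{Step 3: isolating one state.} Let $M_0\in\Theta$ be arbitrary. The complement $\Omega$ of $\Theta+J[N]$ is open and dense in $J$, so $\Omega+\Omega=J$. Since $t\geq3$, we can choose $M_1,\dots,M_{t-1}\in\Omega$ with $\sum_{i=0}^{t-1}M_i=0$. Then $\sum_i(M_{i+1}-pM_i)=0$, so there are classes $e_i$ of degree $2g+1$, indexed by $\Z/t\Z$, with $e_{i+1}-e_i=M_{i+1}-pM_i$. These classes are very ample, so they contain pairwise disjoint reduced divisors $E_i$ that avoid $R$.

The chain $b=(E_i,M_i)$ is reduced and singular. By Step 2, for each $\eta\in B$ some $M_i+p^i\eta$ lies in $\Theta$, and our choice forces $i=0$. Thus $\Theta+B\subseteq\Theta$. This gives $B\subseteq T$, which contradicts $N^2>|T|$.
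\end{proof}

\section{Covers with a unique pencil}\label{unique}

Proposition \ref{cube} says nothing about any particular pair of divisors. In this section, we apply it on a cover where there is only one pencil that it can produce.

\subsection{Solitary pencils}

\begin{definition}
A function $z$ of degree $d\geq1$ on a complete curve is \emph{solitary} if every non-constant function of degree at most $d$ on that curve is a M\"obius transform of $z$.
\end{definition}

\begin{lemma}\label{solitary}
For every $d\geq1$, there is a constant $n(d)\geq\max(d,p)$ with the following property. Let $V\to Y$ be a cyclic cover of complete curves, of prime degree $n>n(d)$, with exactly $2d$ branch points. Suppose that $V$ has a non-constant function of degree at most $d$. Then $k(V)=k(Y)(z)$ for a solitary function $z$ of degree $d$ such that $z^n\in k(Y)$. As a function on $Y$, $z^n$ has $d$ simple zeros and $d$ simple poles, and these are the branch points.
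\end{lemma}

\begin{proof}
Let $k(C)\subseteq k(V)$ be the subfield generated by all functions of degree at most $d$, with $C$ a complete curve. We build it from a rational function field of index at most $d$ by adjoining such functions one at a time. Each proper step at least halves the index, so there are at most $\log_2d$ steps. By Castelnuovo's inequality \cite[Thm.\ 3.11.3]{Stichtenoth}, a step turns a field of genus $\gamma$ into one of genus at most $d\gamma+d^2$. Hence the genus of $C$ is at most some constant $c(d)$. Take $n(d)=\max(d,p,2c(d)+1)$.

The Galois group of $V\to Y$ preserves $k(C)$. It acts faithfully on it, because functions from $Y$ have degree divisible by $n>d$ on $V$. It has a fixed point on $V$, hence on $C$. The Riemann--Hurwitz formula then shows that the genus of $C$ is either $0$ or at least $(n-1)/2$, so it is $0$. Diagonalising the action, we find $k(C)=k(z)$ with $f:=z^n\in k(Y)$, and $k(V)=k(Y)(z)$.

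The degree $d_0$ of $z$ on $V$ is at most $d$, and equals the degree of $f$ on $Y$. All $2d$ branch points lie in the support of $\dv f$, which has at most $2d_0$ points. So $d_0=d$, and $f$ has the stated divisor. Finally, a non-constant function of degree at most $d$ on $V$ lies in $k(z)$, so it has degree one in $z$.
\end{proof}

\subsection{Application to cuspidal isomorphisms}
By a \emph{fibre} of a non-constant function on a complete curve, we mean the pull-back of a point of $\mathbf{P}^1$ as a divisor.

\begin{proposition}\label{fibres}
Let $\alpha\colon\pi(Y,Y(k))\to\pi(Y',\Sigma')$ be cuspidal.
\begin{enumerate}
\item If $D$ is a principal divisor on $Y$, then $D'$ is principal.
\item For every non-constant function $f$ on $Y$, there is a function $f'$ on $Y'$ such that $F'$ is a fibre of $f'$ whenever $F$ is a fibre of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $f$ has degree $d$ and only simple zeros and poles. Choose a prime $n>n(d)$, and let $V\to Y$ be the cover given by $z^n=f$. The function $z$ has degree $d$ on $V$. It has a simple zero, so it is separable and has infinitely many reduced fibres. By Proposition \ref{cube} applied to $V$, two of these have linearly equivalent images in $V'$. The images are disjoint, so $V'$ has a function of degree $d$.

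The cover $V'\to Y'$ is cyclic of degree $n$ and is branched exactly at the support of $(\dv f)'$. Lemma \ref{solitary} gives a solitary function $z'$ of degree $d$ on $V'$ with $f':=(z')^n\in k(Y')$. The characters $\chi_{f',n}$ and $(\chi_{f,n})'$ have the same kernel, so $\dv f'$ is congruent modulo $n$ to a multiple of $(\dv f)'$. Both divisors have coefficients $\pm1$ on the same support, and $n\geq3$. After replacing $z'$ by $1/z'$ if necessary, we conclude that
$$\dv f'=(\dv f)'.$$

This proves (1) for principal divisors with coefficients in $\{0,\pm1\}$. These generate all principal divisors. Indeed, for any point $P$ there is a principal divisor $P+R_1-R_2$ with $R_1$ and $R_2$ reduced, disjoint, and avoiding any given finite set. Adding or subtracting such divisors, with new supports each time, removes all multiplicities. Thus (1) holds.

We return to $f$ as above, and apply (1) on $V$. The polar divisor of $z$ is the reduced preimage of the poles of $f$, so its image is the polar divisor of $z'$. If $F$ is any other fibre of $z$, then $F'$ is disjoint from this polar divisor and linearly equivalent to it. Their difference is the divisor of a function of degree $d$. Since $z'$ is solitary, $F'$ is a fibre of $z'$. The push-forward of the fibre $z=a$ to $Y$ is the fibre $f=a^n$, and likewise on $Y'$. This proves (2) for $f$.

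In general, write $f=f_1^{p^r}$ with $f_1$ separable. The fibres of $f$ are $p^r$ times those of $f_1$, and a suitable M\"obius transform of $f_1$ has only simple zeros and poles. So (2) follows from the case already treated.
\end{proof}

\section{Reconstruction of the complete curve}\label{complete}

\subsection{The case where all points are marked}
We use the fundamental theorem of projective geometry in the following form \cite{Faure}. An injective map between projective spaces over fields that sends collinear points to collinear points, and whose image does not lie in a line, is induced by a linear map that is twisted by an embedding of the fields.

\begin{proposition}\label{birational}
If $\alpha\colon\pi(X,X(k))\to\pi(X',S')$ is cuspidal, then there is an isomorphism of schemes $X\to X'$ that sends $P$ to $P'$ for all $P\in X(k)$.
\end{proposition}

\begin{proof}
Let $g$ be the common genus of $X$ and $X'$, and let $L$ be a line bundle of degree $2g+2$ on $X$. By Proposition \ref{fibres}(1), $D\mapsto D'$ is an injective map $|L|\to|L'|$ for some line bundle $L'$ of the same degree on $X'$. Both bundles are very ample, and both linear systems have dimension $g+2$.

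A line in $|L|$ consists of a fixed divisor plus the fibres of a function. By Proposition \ref{fibres}(2), its image lies in a line. Next, choose $P\in X(k)$ and distinct $D_1,D_2,D_3\in|L|$ such that $P$ lies on $D_1$ and $D_2$ but not on $D_3$. Every divisor on the line through $D_1'$ and $D_2'$ contains $P'$, and $D_3'$ does not. So the image of $|L|$ is not contained in a line.

Hence our map comes from an injective semilinear map $\Ho^0(X,L)\to\Ho^0(X',L')$. Every embedding of $k$ into itself is an automorphism, so this map is bijective. A section vanishes at $P$ if and only if its image vanishes at $P'$. The induced isomorphism of schemes between the projective spaces in which $L$ and $L'$ embed $X$ and $X'$ therefore sends $P$ to $P'$ for all $P$. It maps the irreducible curve $X$ into $X'$, hence onto $X'$.
\end{proof}

\subsection{The case of finitely many marked points}
The following is a more precise form of Theorem \ref{main2}.

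\begin{theorem}\label{approx}
Let $(X,S_1)$ be a marked curve with $S_1$ finite. There is a finite set $S_0\supseteq S_1$ with the following property. For every finite $S\supseteq S_0$ and every isomorphism $\alpha\colon\pi(X,S)\to\pi(X',S')$, there is an isomorphism of schemes $X\to X'$ that sends $P$ to $P'$ for all $P\in S_1$.
\end{theorem}

\begin{proof}
Choose finite sets $S_1\subseteq S_2\subseteq\cdots$ with union $X(k)$. Let $\mathcal M_m$ be the set of $k$-isomorphism classes of pairs $(X',\iota)$, with $X'$ a complete curve and $\iota\colon S_m\to X'(k)$ injective, such that
\begin{itemize}
\item some isomorphism $\pi(X,S_m)\to\pi(X',\iota(S_m))$ induces the bijection $\iota$;
\item no isomorphism of schemes $X\to X'$ agrees with $\iota$ on $S_1$.
\end{itemize}
These sets are finite by Theorem \ref{tamagawa}(2), and dividing by inertia groups gives maps $\mathcal M_{m+1}\to\mathcal M_m$.

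Suppose the theorem is false. Then all $\mathcal M_m$ are non-empty, and hence so is their inverse limit. Choosing representatives one after the other, we find a single curve $X'$ and an injection $\iota\colon X(k)\to X'(k)$ whose restriction to each $S_m$ defines an element of $\mathcal M_m$.

Let $\mathcal I_m$ be the non-empty set of isomorphisms $\pi(X,S_m)\to\pi(X',\iota(S_m))$ that induce $\iota$. The automorphism group of a finitely generated profinite group is profinite, and inducing $\iota$ is a closed condition. So $\mathcal I_m$ is compact, and the inverse limit of the $\mathcal I_m$ is non-empty. All elements of $\mathcal I_m$ are cuspidal by Theorem \ref{tamagawa}(1). An element of the limit is therefore a cuspidal isomorphism $\pi(X,X(k))\to\pi(X',\iota(X(k)))$ that induces $\iota$. By Proposition \ref{birational}, $\iota$ comes from an isomorphism of schemes, which is a contradiction.
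\end{proof}

\section{Locating the punctures and proof of the main theorem}\label{punctures}

Theorem \ref{approx} identifies the points of $S_1$, but not the other points of $S$. In this section, we use chains supported in a suitable $S_1$ to control those. We fix a complete curve $X$ of genus $g\geq1$ and a point $P_0\in X(k)$, and $J$, $\Theta$, $T$ now refer to $X$.

\subsection{Test chains}

\begin{lemma}\label{group}
There is a finite subgroup $G\subset J$ such that
\begin{enumerate}
\item if $\delta\in J$ satisfies $(\Theta\cap G)+\delta\subseteq\Theta$, then $\delta\in T$;
\item $G$ is not contained in any union of four translates of $\Theta\cup(-\Theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T=\bigcap_{M\in\Theta}(\Theta-M)$, and by noetherianity finitely many $M$ suffice. For $x\in J$, the set of $(y_1,\dots,y_4)\in J^4$ with $x\in\bigcup_j((\Theta\cup(-\Theta))+y_j)$ is closed. These sets have empty intersection as $x$ varies, and again finitely many $x$ suffice. Let $G$ be generated by these points $M$ and $x$.
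\end{proof}

Fix such a $G$ and a class $e\in\Pic(X)$ of degree $2g+1$. Choose pairwise disjoint reduced effective divisors $D_{y,a}$ in the class $e+y$, for $y\in G$ and $1\leq a\leq6$. We call these the \emph{standard divisors}, and we let $S_1$ consist of $P_0$ and all their points. A set of points is \emph{small} if it meets at most four standard divisors. A \emph{test chain} is a reduced chain whose divisors are standard and whose states lie in $G$.

\begin{lemma}\label{test}
Let $t\geq3$, let $M_0\in G$, and let $R$ be small. For $1\leq i\leq t-1$, let $C_i$ be a union of at most two translates of $\Theta$. Then there is a test chain $(E_i,M_i)$ of period $t$, with the given state $M_0$, whose support avoids $R$ and for which $M_i\notin C_i$ when $i\neq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{group}(2), we can choose $M_i\in G\setminus C_i$ for $1\leq i\leq t-3$. The same lemma lets us choose $M_{t-2}\in G\setminus C_{t-2}$ such that $M_{t-1}:=-\sum_{i=0}^{t-2}M_i$ is not in $C_{t-1}$. Since the $M_i$ sum to zero, there are $y_i\in G$, indexed by $\Z/t\Z$, with $y_{i+1}-y_i=M_{i+1}-pM_i$. For each $y$, at least two of the $D_{y,a}$ avoid $R$. So we can take $E_i=D_{y_i,a_i}$ avoiding $R$, with $E_0\neq E_1$.
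\end{proof}

\subsection{Isomorphisms that fix $S_1$}\label{fixing}
In this subsection, $S$ and $S'$ are finite subsets of $X(k)$ that contain $S_1$, and $\alpha\colon\pi(X,S)\to\pi(X,S')$ is an isomorphism with $P'=P$ for all $P\in S_1$. It is cuspidal by Theorem \ref{tamagawa}(1). A chain or character supported in $S_1$ can be viewed on either side.

\begin{lemma}\label{inT}
If $z$ is an elementary chain on $(X,S)$ with small support, then all states of $z'$ lie in $T$.
\end{lemma}

\begin{proof}
Let $\delta_i$ be these states. Since shifts of $z$ are elementary, it suffices to treat $\delta_0$. Let $M\in\Theta\cap G$. By Lemma \ref{test}, there is a test chain $c$ that avoids the support of $z$, with $M_0=M$ and $M_i+\delta_i\notin\Theta$ for $i\neq0$. View $c$ on $(X,S')$, and let $b$ be the chain on $(X,S)$ with $b'=c$. It has the same divisors as $c$, so $b$ and $b+z$ are reduced.

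As $c$ is singular, so is $b$ by Proposition \ref{singular}. The chain $b+z$ has the same states as $b$, so it is singular, and hence so is its image $c+z'$. This forces $M+\delta_0\in\Theta$. Now apply Lemma \ref{group}(1).
\end{proof}

\begin{lemma}\label{fixed}
Every test chain $b$ satisfies $b'=b$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of principal divisors that are integral combinations of standard divisors. It is generated by the divisors
$$D_{y,a}-D_{y,a'}\quad(a\neq a')\qquad\text{and}\qquad D_{x,1}+D_{y,2}-D_{x+y,3}-D_{0,4},$$
since modulo these every combination of degree zero reduces to some $D_{y,1}-D_{0,1}$. Let $W$ be the group of characters $\chi_{f,m}$ with $\dv f\in\Lambda$ and $m$ prime to $p$. This group is divisible.

For $\chi\in W$, the characters $\chi'$ and $\chi$ have the same exponents. So $\chi'\chi^{-1}$ is unramified, and is given by a point $\eta(\chi)\in J$. The map $\eta\colon W\to J$ is a homomorphism. If $c$ is a chain supported in $S_1$ with $\chi_c\in W$, then $c'-c$ is the unramified chain with states $p^i\eta(\chi_c)$.

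Let $\dv f=F-\tilde F$ be one of the above generators; it has small support. Given $m$, choose $t\geq3$ such that $(p-1)m$ divides $N=p^t-1$. Then $\chi_{f,m}$ is a power of $\chi_{f,N}^{p-1}$, which is the character of $z(F,\tilde F;t-1)$. Lemma \ref{inT} shows that $\eta(\chi_{f,m})\in T$. Thus $\eta(W)$ is finite and divisible, and $\eta=0$.

Finally, let $b$ be a test chain, and let $(L_0,D)$ be as in \eqref{digits}. Since $M_0\in G$, we have $L_0=[A]$ for a combination $A$ of standard divisors. Then $(L_0,D)$ defines the same character as $(0,D+NA)$, and $D+NA\in\Lambda$. Hence $\chi_b\in W$, and $b'=b$.
\end{proof}

\begin{proposition}\label{order}
Let $P\in S$, and let $n$ and $n'$ be the orders of $[P-P_0]$ and $[P'-P_0]$ in $J$. Then every prime factor of $n'$ divides $p(p-1)|T|n$.
\end{proposition}

\begin{proof}
We may assume $P\neq P_0$. Choose $a,w\geq1$ with $p^{a+w}\equiv p^a\pmod{nn'}$, and set
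$$\nu:=\sum_{j=0}^{n-1}p^{a+jw}\equiv np^a\pmod{nn'}.$$
The digits of $\nu$ in base $p$ are $0$ and $1$. For large $t$, write $\nu=\sum_{i=1}^{t-1}\varepsilon_ip^{t-1-i}$ with $\varepsilon_i\in\{0,1\}$, and put $\varepsilon_0=\varepsilon_t=0$. Let $E_i=P$ if $\varepsilon_i=1$, and $E_i=P_0$ otherwise. Iterating \eqref{rec} $t$ times with these divisors gives
\begin{equation}\label{around}
M_t=p^tM_0+(p-1)\nu[P-P_0].
\end{equation}
Since $n$ divides $\nu$, there is a chain $z$ with these divisors and $M_0=0$. Let $\delta_i$ be the states of $z'$.

Let $M\in\Theta\cap G$. By Lemma \ref{test}, there is a test chain $b$ that avoids $P$ and $P_0$, whose state at $0$ is $M$, and whose state at each $i\neq0$ lies outside $\Theta-\delta_i$. The chain $b+z$ is reduced, and it is singular because its state at $0$ is $M$. Its image is $b+z'$ by Lemma \ref{fixed}. This image is singular, which forces $M+\delta_0\in\Theta$. Hence $\delta_0\in T$ by Lemma \ref{group}(1).

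Applying \eqref{around} to $z'$, we find
$$(p-1)np^a[P'-P_0]=(p-1)\nu[P'-P_0]=(1-p^t)\delta_0\in T,$$
so $n'$ divides $(p-1)np^a|T|$.
\end{proof}

\subsection{Main result}\label{final}
The sets $S_\cP$ in Theorem \ref{main} are finite by a theorem of Boxall. We recall the argument, since we need to allow $p\in\cP$.

\begin{lemma}[\cite{Boxall}]\label{boxall}
If $g\geq2$ and $\cP$ is a finite set of primes, then $S_\cP$ is finite.
\end{lemma}

\begin{proof}
Embed $X$ in $J$ by $P\mapsto[P-P_0]$, and let $m=\prod_{\ell\in\cP}\ell^2$. Choose a finite field over which $X$, $P_0$ and all points of $J[m]$ are defined, and let $\varphi$ be its Frobenius. For $\ell\in\cP$, we have $\varphi\equiv1\pmod{\ell^2}$ on the divisible group $J[\ell^\infty]$. By the binomial formula, $1+\varphi+\dots+\varphi^{r-1}$ acts on this group as $r$ times an automorphism.

Let $x\in S_\cP$ with $\varphi x\neq x$, and choose $r$ such that $r(\varphi x-x)$ has prime order. Then $y:=\varphi^rx-x$ has prime order, so it is a non-zero point of $J[m]$, and $x\in X\cap(X-y)$. This intersection is finite, because no non-zero translation preserves $X$ when $g\geq2$. As $\varphi$ has only finitely many fixed points, the lemma follows.
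\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S_0$ be the set provided by Theorem \ref{approx} for our $S_1$. Let $S\supseteq S_0$ be finite, and suppose that $\pit(U')\cong\pi(X,S)$. By Theorems \ref{tamagawa}(1) and \ref{approx}, $U'$ is isomorphic as a scheme to $X-S'$ for some $S'\supseteq S_1$, in such a way that the resulting isomorphism $\pi(X,S)\to\pi(X,S')$ has $P'=P$ for all $P\in S_1$. We are therefore in the situation of Subsection \ref{fixing}. Since $|S'|=|S|$, it suffices to show that $S'\subseteq S$ for the sets $S$ in the theorem.

(1) Let $\cP$ be so large that it contains the prime factors of $p(p-1)|T|$ and that $S_0\subseteq S_\cP$. Take $S=S_\cP$, which is finite by Lemma \ref{boxall}. By Proposition \ref{order}, $P'\in S_\cP$ for every $P\in S_\cP$.

(2) Let $n$ be such that $S_0\subseteq X[n]$, and take $S=X[n]$. We first note that $T=0$. Indeed, for non-zero $M\in J$ we have $\Ho^0(X,\mathcal B\otimes M)\cong\Ho^0(X,M^{\otimes p})$, and $0\in\Theta$ exactly when $X$ is supersingular. So $\Theta$ is either $\{0\}$ or the set of non-zero elements of a group of order $p$, and neither set is preserved by a non-zero translation.

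We now use the group law of $X$. Suppose that $x,x+v,y,y+v\in S$ are distinct. The two divisors $(x+v)+(y)$ and $(x)+(y+v)$ are linearly equivalent and define an elementary chain with small support. By Lemma \ref{inT} and \eqref{jump}, their images are linearly equivalent, which means that
$$(x+v)'-x'=(y+v)'-y'.$$
For $v\neq0$ and arbitrary $x,y\in S$, we can compare both sides with a third point outside $\{x,x\pm v,y,y\pm v\}$, since $|S|\geq|S_1|>6$. So the identity holds for all $x,y,v\in S$. As $P_0'=P_0$, the map $x\mapsto x'$ is a homomorphism from $X[n]$ to $X(k)$, and its image lies in $X[n]$.
\end{proof}

\begin{remark}
The special shape of $S$ is used only in the last step. For $g\geq2$ and any finite $S\supseteq S_0$, the proof shows that a curve with the same tame fundamental group as $X-S$ is isomorphic to $X-S'$, where $S_1\subseteq S'\subseteq S_\cP$. Here, $\cP$ is the set of primes that divide $p(p-1)|T|$ or the order of some $[P-P_0]$ with $P\in S$. We have not been able to locate $S'$ exactly inside $S_\cP$ for general $S$.
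\end{remark}

\end{document}
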